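# Finite-time vacuum formation for the quantum Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth solutions of the quantum Navier–Stokes equations with positive density can break down in finite time: the density vanishes and the velocity becomes unbounded. Let $\nu$ be the viscosity and $\kappa$ the scaled Planck constant. With no forcing, or in a harmonic trap, this happens in every dimension $d$ and for every pressure exponent once $\kappa^2\ge(1+C_0/d)\nu^2$, where $C_0$ is an absolute constant. With a smooth time-dependent potential it happens for every $\kappa>\nu$. This last condition is sharp in dimension one.

## 1. Introduction

We consider the quantum Navier–Stokes system [3]

$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho u)=0,\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P(\rho)
=2\nu\operatorname{div}(\rho\,\mathbb Du)+2\kappa^2\rho\nabla\frac{\Delta\sqrt\rho}{\sqrt\rho}-\rho\nabla\Phi
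\end{aligned}\tag{QNS}
$$

on $\mathbb R^d$ or $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. Here $\mathbb Du$ is the symmetric gradient and $P=a\rho^\gamma$. Throughout, $a,\nu,\kappa>0$ and $\gamma\ge1$.

### Previous results

Global weak solutions were constructed by Jüngel [15], Antonelli–Spirito [1], Lacroix-Violet–Vasseur [17] and Carles–Carrapatoso–Hillairet [5]. Faupin, Lacroix-Violet and Lequeurre [8] treated the isothermal system in a harmonic trap, in any dimension. These solutions allow vacuum. They leave open whether vacuum can arise from smooth positive data.

Global regularity for large data is known in the following cases.

* For $d=1$, it holds when $\kappa=\nu$ (Jüngel [16], Charve–Haspot [6]) and when $\kappa\le\nu$, $\gamma\ge7/4$ (Chen–Zhao [7]). The case $\kappa>\nu$ is left open in [7, Remark 1.1].
* For $d=2,3$ and $\kappa=\nu$, following Haspot [11], it was proved by Huang–Meng–Zhang [13] on the torus, by Huang–Gu–Lei [12] on $\mathbb R^d$, and by Gu–Huang–Lei [10] with far-field vacuum. These results assume $\gamma<8/3$ if $d=3$.

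Singularities are known for other models. Audiard [2] obtained vacuum formation for $\nu=0$ from the Madelung transform. Gu–Huang [9] constructed implosions for Korteweg fluids with viscosity $\rho^\beta$, $\beta<1/2$. To our knowledge, no singularity has been constructed for (QNS).

### Results

Call data *admissible* if $\rho_0$ is positive and bounded, and $u_0$ and $\nabla\log\rho_0$ are bounded together with all their derivatives. A smooth solution is *regular* if $(\rho,\,u-\dot\ell x/\ell)$ is admissible, uniformly on compact time intervals. Here $\ell=1$ on the torus, and $\ell=\cos(\sqrt\lambda\,t)$ when $\Phi=\lambda|x|^2/2$, in which case we only use times before the first zero of $\ell$. Regular solutions exist locally and are unique (Section 2).

**Theorem 1 (blow-up without forcing).** *There is an absolute constant $C_0$ with the following property. Let $d\ge1$ and*

$$\kappa^2\ge(1+C_0/d)\,\nu^2. \tag{1.1}$$

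*Consider (QNS) on $\mathbb T^d$ with $\Phi=0$, or on $\mathbb R^d$ with $\Phi=\lambda|x|^2/2$, $\lambda\ge0$. Let $(\rho^\circ,u^\circ)$ be admissible and $0<R\le1/8$.*

*For every sufficiently small $T>0$ there are admissible data, equal to $(\rho^\circ,u^\circ)$ for $|x|\ge R$, whose regular solution exists on $[0,T)$ and satisfies*

$$\rho(t,x)\asymp(T-t+|x|^2)^\alpha\quad(|x|\le R),\qquad \sqrt{T-t}\;u\big(t,\sqrt{T-t}\,y\big)\xrightarrow[t\to T]{}U(y),$$

*the limit being locally uniform. The exponent $\alpha\in(1,3)$ and the smooth field $U\not\equiv0$ depend only on $d,\nu,\kappa$. The density stays bounded above, and bounded below on compact sets not containing $0$. If $d\ge3$, then*

$$\|\sqrt{\rho_0}-\sqrt{\rho^\circ}\|_{H^1}^2+\|\sqrt{\rho_0}\,u_0-\sqrt{\rho^\circ}\,u^\circ\|_{L^2}^2\le CR^{d-2},\tag{1.2}$$

*with $C$ independent of $R$ and $T$.*

Thus for $d\ge3$, under (1.1), blow-up data are dense among admissible data in the energy topology. Taking $\gamma=1$, $\rho^\circ=e^{-\sqrt{1+|x|^2}}$, $u^\circ=0$ and normalizing the mass gives blow-up for the system of [8], from data with finite energy and BD entropy.

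**Theorem 2 (blow-up for every $\kappa>\nu$).** *Let $d\ge1$, $\kappa>\nu$ and $T>0$. There is $\Phi\in C_c^\infty((0,\infty)\times\mathbb T^d)$ such that the regular solution with data $(1,0)$ exists on $[0,T)$ and satisfies $\min\rho(t)\to0$ and $\|u(t)\|_\infty\to\infty$ as $t\to T$.*

The force per unit mass, $-\nabla\Phi$, is smooth through the singular time. To show that the condition on $\kappa$ is sharp, we prove a version of the known regularity results that allows such potentials.

**Theorem 3.** *Suppose that $d=1$ and $\kappa\le\nu$, or that $d\ge1$, $\gamma=1$ and $\kappa=\nu$. Then for every $\Phi\in C^\infty([0,\infty)\times\mathbb T^d)$, all regular solutions on $\mathbb T^d$ are global.*

**Corollary.**

1. *On $\mathbb T$, global regularity holds for all admissible data and all smooth potentials if and only if $\kappa\le\nu$.*
2. *Let $\gamma=1$, $\Phi=0$ and $\kappa\ge\nu$. Global regularity holds on $\mathbb T^d$ for all $d$ if and only if $\kappa=\nu$.*

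We do not compute $C_0$. We do not settle the unforced problem for $1<\kappa^2/\nu^2<1+C_0/d$, or the case $d\ge2$, $\kappa<\nu$.

Both constructions use the effective velocity of Bresch–Desjardins and Jüngel, which is complex when $\kappa>\nu$, as noted in [7]. Theorem 1 rests on an exact self-similar solution, found by continuing the profile equation to a complex sector. Theorem 2 uses a faster collapse around a thin viscous layer.

## 2. Preliminaries

Rescaling time and velocity, we assume from now on that $\kappa=1$. With $w=\nabla\log\rho$, (QNS) gives

$$
\begin{aligned}
u_t+u\cdot\nabla u&=\nu\big(\Delta u+\nabla\operatorname{div}u+2(\mathbb Du)w\big)+\Delta w+w\cdot\nabla w-P'(\rho)w-\nabla\Phi,\\
w_t&=-\nabla(u\cdot w+\operatorname{div}u).
\end{aligned}\tag{2.1}
$$

**Effective velocities.** Let $c+c'=2\nu$ and $cc'=1$. If $u$ is curl-free, or if $\nu=1$, adding $c$ times the second equation to the first shows that $V=u+cw$ satisfies

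$$V_t+(u-c'w)\cdot\nabla V-c'\Delta V=-P'(\rho)w-\nabla\Phi.\tag{2.2}$$

When $\nu<1$ we write
$$c=\nu+i\delta=e^{i\theta},\qquad 0<\theta<\pi/2,\qquad c'=\bar c.$$
Every complex $V$ is then uniquely $\mathsf u(V)+c\,\mathsf w(V)$ with $\mathsf u,\mathsf w$ real. Put $\Lambda(V)=\mathsf u(V)-\bar c\,\mathsf w(V)$. For curl-free fields, the $\mathsf u$- and $\mathsf w$-components of (2.2) are exactly the two equations (2.1).

**Removing the trap.** If $\Phi=\lambda|x|^2/2$, we rescale as in [5]:
$$\rho=\ell^{-d}\hat\rho(\hat t,x/\ell),\qquad u=\dot\ell x/\ell+\ell^{-1}\hat u(\hat t,x/\ell),\qquad \hat t=\int_0^t\ell^{-2}.$$
The data are unchanged. Since $\ddot\ell=-\lambda\ell$, the new unknowns satisfy the continuity equation and (2.1) with $\Phi=0$ and with $P'$ replaced by
$$\varpi(\hat t,\hat\rho)=a\gamma\,\ell^{2-d(\gamma-1)}\hat\rho^{\gamma-1}-2\nu\ell\dot\ell .$$
We have $\hat T-\hat t\sim(T-t)/\ell(T)^2$, so it suffices to prove Theorem 1 in these variables. We drop the hats. On the torus, $\varpi=P'$.

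**Local theory.** For $Z=(u,w)$, write (2.1) as

$$Z_t=\mathcal AZ+\mathcal B(Z,\nabla Z)-(\varpi w+\nabla\Phi,\,0),\qquad \rho=\rho_0e^{-\int_0^t(\operatorname{div}u+u\cdot w)},\tag{2.3}$$

where $\mathcal B$ is bilinear, the second component of $\mathcal B(Z,\nabla Z)$ is $-\nabla(u\cdot w)$, and
$$\mathcal AZ=\big(\nu\Delta u+\nu\nabla\operatorname{div}u+\nabla\operatorname{div}w,\ -\nabla\operatorname{div}u+\nu(\Delta-\nabla\operatorname{div})w\big).$$
The last term vanishes on gradients. The symbol of $\mathcal A$ has eigenvalues among $-\nu|\xi|^2,-c|\xi|^2,-c'|\xi|^2$. Hence $e^{t\mathcal A}$ is convolution with a Schwartz kernel at scale $\sqrt t$.

Let $X$ be the space of fields that are bounded and uniformly continuous together with their gradients, with the $C^1$ norm $\|\cdot\|$. Then $\|e^{t\mathcal A}f\|\lesssim t^{-1/2}\|f\|_\infty$ for $t\le1$. The contraction principle gives a unique local solution of (2.3) in $C_tX$. It depends continuously on $(Z_0,\rho_0^{\gamma-1})\in X\times L^\infty$ and continues as long as $\|Z\|$ is bounded.

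Higher derivatives propagate, because the differentiated equations are linear in the highest derivative. The curl of $w$ solves the heat equation and so stays zero. Then $\partial_t(w-\nabla\log\rho)=0$. Admissible data therefore give a unique regular solution.

## 3. An exact self-similar solution

**Proposition 4.** *Under (1.1) there are $\alpha\in(1,3)$, a smooth function $\Gamma\asymp(1+|y|^2)^\alpha$ and a smooth radial field $U$ with $\operatorname{div}U(0)=\alpha$ such that, with $\tau=T-t$,*
$$\rho_*=\tau^\alpha\Gamma(x/\sqrt\tau),\qquad u_*=\tau^{-1/2}U(x/\sqrt\tau)$$
*solves (QNS) on $\mathbb R^d$ with $P=\Phi=0$. With $W=\nabla\log\Gamma$, the pair $\mathcal Z=(U,W)$ satisfies $|\mathcal Z|\lesssim\langle y\rangle^{-1}$ and $|\nabla\mathcal Z|\lesssim\langle y\rangle^{-2}$.*

In Sections 3.1–3.3 all implicit constants are absolute. Set
$$b=d/2,\qquad \eta=\frac{\nu}{\delta\sqrt b}.$$
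Condition (1.1) says $\eta^2\le2/C_0$, so we may take $\eta$ as small as we wish.

### 3.1 The profile equation

For $V=2i\delta q$ we have $\Lambda(V)=-2(\bar cq+\nu\bar q)$. So (2.2) without pressure or potential reads
$$q_t=\bar c\Delta q+2(\bar cq+\nu\bar q)\cdot\nabla q.$$
The ansatz $q=\dfrac{cx}{2\tau}\,p(s)$, with $s=\dfrac{c|x|^2}{4\tau}$, reduces this to

$$sp''+(b+1-s)p'-p+(p+\nu\bar c\,\bar p)(p+2sp')=0\qquad(\arg s=\theta).\tag{3.1}$$

Let $\psi_0=1/(8\sqrt b)$. For $\eta\le1$ we have $\tan\theta\ge b^{-1/2}$, so $\theta>2\psi_0$. We seek $p$ holomorphic in
$$\Sigma=\{s:\ \psi_0<\arg s<2\theta-\psi_0\}.$$
The reflection $s\mapsto c^2\bar s$ preserves $\Sigma$. Thus $p^*(s)=\overline{p(c^2\bar s)}$ is holomorphic in $\Sigma$, and equals $\bar p$ on the ray $\arg s=\theta$. Equation (3.1) follows by differentiating

$$sp'+sp^2+(b-s)p+\phi[p,p]=\text{const},\qquad \phi[p_1,p_2](s)=\nu\bar c\int_0^sp_1^*\,(p_2+2\sigma p_2')\,d\sigma.$$

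Without $\phi$, this is solved by $p_0=1/(s-b)$. For $p=p_0+g$ it becomes

$$\mathcal Lg:=sg'+\Big(b-s+\frac{2s}{s-b}\Big)g=-sg^2-\phi[p,p]+\text{const}.\tag{3.2}$$

Let $D=|s-b|$ and $D^*=|s-c^2b|$. For $s=|s|e^{i\psi}\in\Sigma$,

$$D^2=(|s|-b)^2+4b|s|\sin^2(\psi/2)\gtrsim(|s|-b)^2+|s|+b,\tag{3.3}$$

where we used $b\ge1/2$. By reflection the same lower bound holds for $D^*$. Since $D+D^*\ge2\delta b$ and $|s|\le D+b$, we also have

$$|s|+b\le2(D+D^*)/\delta.\tag{3.4}$$

On holomorphic functions in $\Sigma$ we use the complete norms
$$\|g\|_1=\sup(D|g|+D^2|g'|),\qquad\|h\|_0=\sup(|h|+D|h'|).$$

### 3.2 The linear problem

**Lemma 5.** *There is a linear map $h\mapsto(g,h_0)$, with $h_0\in\mathbb C$, such that $\mathcal Lg=h-h_0$ and $\|g\|_1\lesssim\|h\|_0$.*

*Proof.* Assume $\|h\|_0\le1$. Then $H=((s-b)h)'$ satisfies $|H|\le1$. Define $h_0$ by
$$\int_{\arg\sigma=2\psi_0}\sigma^be^{-\sigma}(H-h_0)\,d\sigma=0.$$
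Euler's integral gives $|h_0|\le(\cos2\psi_0)^{-b-1}\lesssim1$. The function
$$k(s)=\int_0^1t^be^{(1-t)s}\big(H(ts)-h_0\big)\,dt$$
solves

$$sk'+(b+1-s)k=H-h_0.\tag{3.5}$$

We claim that $|k|\lesssim1/D$.

Let $x=\operatorname{Re}s$. If $x>0$, Cauchy's theorem and the choice of $h_0$ allow us to replace $\int_0^1$ by $-\int_1^\infty$. Use the first formula for $x\le b$ and the second for $x>b$. The inequality $t^b\le e^{b(t-1)}$ gives $|k|\lesssim|x-b|^{-1}$. Stirling's formula gives $|k|\lesssim\int_0^\infty t^be^{b(1-t)}dt\lesssim b^{-1/2}$. Hence
$$|k|\lesssim(\sqrt b+|x-b|)^{-1}.$$
This proves the claim when $\psi\ge3\pi/4$. It also proves it when $\psi\le4\psi_0$, since then $\operatorname{Im}s\le x/\sqrt b\lesssim\sqrt b+|x-b|$.

For $4\psi_0<\psi<3\pi/4$, integrate (3.5) along the circular arc from $s_0=|s|e^{2i\psi_0}$ to $s$, with integrating factor $s^{b+1}e^{-s}$. By the previous case and (3.3), $|k(s_0)|\lesssim|s|^{-1/2}$. For $0\le\psi'\le\psi$ we have $\cos\psi'-\cos\psi\ge c_1\psi(\psi-\psi')$, with $c_1>0$ absolute. Therefore
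$$|k(s)|\lesssim|s|^{-1/2}e^{-c_1|s|\psi^2/2}+\int_{2\psi_0}^\psi e^{-c_1|s|\psi(\psi-\psi')}d\psi'\lesssim\frac1{|s|\psi}\le\frac1{\operatorname{Im}s}.$$
Together with $|k|\lesssim|x-b|^{-1}$, this proves the claim.

Now put
$$g=\frac{sk}{(s-b)^2}-\frac{h-h_0}{s-b}.$$
By (3.5), $((s-b)^2g)'=(s-b)k$, that is, $g'=(k-2g)/(s-b)$. Hence
$$\mathcal Lg=\frac{sk}{s-b}-(s-b)g=h-h_0.$$
Since $|s|\lesssim D^2$, the formulas for $g$ and $g'$ give $|g|\lesssim D^{-1}$ and $|g'|\lesssim D^{-2}$. ∎

### 3.3 The fixed point

By (3.3), $\|sg_1g_2\|_0\lesssim\|g_1\|_1\|g_2\|_1$. If $\|p_1\|_1,\|p_2\|_1\le1$, then (3.4) gives
$$|\phi[p_1,p_2]'|\lesssim\nu\,\frac{|s|+b}{D^*D^2}\lesssim\frac\nu\delta\Big(\frac1{DD^*}+\frac1{D^2}\Big).$$
By (3.3), $D$ and $D^*$ are $\gtrsim\sqrt b$, and the integrals of $D^{-2}$ and $(D^*)^{-2}$ along any ray of $\Sigma$ are $\lesssim b^{-1/2}$. Thus
$$\|\phi[p_1,p_2]\|_0\lesssim\eta\,\|p_1\|_1\|p_2\|_1.$$
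We have $\|p_0\|_1=2$. For $\eta$ below an absolute constant, Lemma 5 and the contraction principle therefore solve (3.2), with $\|g\|_1\lesssim\eta$.

The function $p$ extends continuously to $0$, and $\alpha:=-d\operatorname{Re}p(0)=2+O(\eta)$. We fix $C_0$ so large that the contraction applies and $\alpha\in(1,3)$.

### 3.4 Proof of Proposition 4

The fields corresponding to $q$ are
$$U(y)=-y\operatorname{Re}p(c|y|^2/4),\qquad W(y)=y\operatorname{Re}\big(c\,p(c|y|^2/4)\big).$$
They are $C^1$ and have the stated decay, because $\|p\|_1<\infty$. Away from $0$, the field $U+cW$ solves an equation expressing its Laplacian as a polynomial in $y$, the field and its gradient. Since the field is $C^1$, the equation holds weakly across $0$, and elliptic regularity gives smoothness.

Define $\Gamma$ by $\nabla\log\Gamma=W$ and $\Gamma(0)=1$. The second equation of (2.1) says that $\frac12y\cdot W+U\cdot W+\operatorname{div}U$ is constant. Its value at $0$ is $\alpha$. This identity is the continuity equation for $\rho_*$. It also gives $y\cdot\nabla\log\Gamma=2\alpha+O(|y|^{-2})$, whence $\Gamma\asymp(1+|y|^2)^\alpha$. ∎

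## 4. Proof of Theorem 1

We select finitely many parameters in the data by a topological argument, in the tradition of Bricmont–Kupiainen and Merle–Zaag. Constants may now depend on everything except $T$ and the parameters $\varepsilon,\xi,n$ introduced below.

### 4.1 The linearized flow

Use the variables $y=x/\sqrt\tau$ and $s=\log(T/\tau)$. The linearization of the pressureless system (2.3) at $\mathcal Z$ is

$$\zeta_s=\big(\mathcal A-\tfrac12y\cdot\nabla-\tfrac12\big)\zeta+\mathcal V\zeta,\qquad \mathcal V\zeta=\mathcal B(\mathcal Z,\nabla\zeta)+\mathcal B(\zeta,\nabla\mathcal Z).\tag{4.1}$$

Without $\mathcal V$, its solution operator is
$$S_0(s)f=e^{-s/2}\big(e^{(1-e^{-s})\mathcal A}f\big)(e^{-s/2}\,\cdot),\qquad\|S_0(s)\|_{X\to X}\lesssim e^{-s/2}.$$
For $s\le1$, $S_0(s)$ maps $L^\infty$ to $C^1$ and to $C^{3/2}$ with norms $O(s^{-1/2})$ and $O(s^{-3/4})$. The same bounds hold with the weight $\langle y\rangle$. Duhamel's formula defines the solution operator $S(s)$ of (4.1), and $\|S(s)f\|\lesssim s^{-1/2}\|f\|_\infty$ for $s\le1$.

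Let $K=S(1)$, and let $X_0$ be the closure of $C_c^\infty$ in $X$. Since $|\mathcal V\zeta|\lesssim\langle y\rangle^{-1}\|\zeta\|$, Duhamel's formula and the Arzelà–Ascoli theorem show that $K-S_0(1)$ is compact from $X$ into $X_0$. So the essential spectral radius of $K$ is at most $e^{-1/2}$.

Choose $\vartheta\in(e^{-1/2},1)$ such that $K$ has no spectrum of modulus $\vartheta$. The spectral projection $\Pi$ for the part of modulus greater than $\vartheta$ is real and has finite rank. Call its range $E$. For some $\vartheta_-<\vartheta<\vartheta_+$,

$$\|K^n(1-\Pi)\|\lesssim\vartheta_-^n,\qquad\|K^{-n}\Pi\|\lesssim\vartheta_+^{-n}.\tag{4.2}$$

**Lemma 6.** *There is a linear map $\xi\mapsto(u_\xi,\varphi_\xi)$ from $E$ to $C_c^\infty$ such that $J\xi=(u_\xi,\nabla\varphi_\xi)$ satisfies $\Pi J\xi=\xi$.*

*Proof.* On $X/X_0$, the operator $K^n$ agrees with $S_0(n)$. Writing $f\in E$ as $K^nK^{-n}f$, we get $\operatorname{dist}(f,X_0)\lesssim e^{-n/2}\vartheta^{-n}\to0$. So $E\subset X_0$.

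The second component of $\mathcal V\zeta$ is a gradient. Hence the curl of the second component of a solution of (4.1) solves a rescaled heat equation, and its supremum decays at least like $e^{-s}$. The same argument then shows that the second component of $f\in E$ is a gradient $\nabla\varphi$.

Since $f\in X_0$, we have $\varphi=o(|y|)$. Cutting off and mollifying, we approximate $f$ in $X$ by pairs $(u,\nabla\tilde\varphi)$ with $u,\tilde\varphi\in C_c^\infty$. Doing this for a basis of $E$ gives a map $J_0$ with $\Pi J_0$ close to the identity. Take $J=J_0(\Pi J_0)^{-1}$. ∎

### 4.2 The data and the error terms

Multiply $\rho_*$ by $R^{-2\alpha}$. It remains a pressureless solution, with $Z_*=\tau^{-1/2}\mathcal Z(x/\sqrt\tau)$. Let $\chi_R$ be a standard cutoff, equal to $1$ for $|x|\le R/2$ and supported in $|x|<R$. For $\xi\in E$ with $\|\xi\|\le1$, set
$$
\begin{aligned}
\log\rho_0&=\chi_R\log\rho_*(0)+(1-\chi_R)\log\rho^\circ+\varphi_\xi(x/\sqrt T),\\
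u_0&=\chi_Ru_*(0)+(1-\chi_R)u^\circ+T^{-1/2}u_\xi(x/\sqrt T).
\end{aligned}
$$
We take $T\le R^2$ so small that the last terms are supported in $|x|<R/2$.

These data are admissible, and $\rho_0\asymp\rho_*(0)$ for $|x|\le R$. On that ball, $\rho_0\le C$ and $|Z_0|\le C/|x|$, with $C$ independent of $R$ and $T$. This proves (1.2).

On $\mathbb R^d$ let $\chi=1$. On the torus, regard the solution as periodic, and take $\chi\in C_c^\infty((-\frac34,\frac34)^d)$ equal to $1$ near the cube $[-\frac12,\frac12]^d$. Define on $\mathbb R^d$
$$\zeta(s,y)=\sqrt\tau\,(\chi Z-Z_*)(t,\sqrt\tau\,y).$$
Both $Z_*$ and $\nabla Z_*$ are bounded away from $x=0$, uniformly in time. Hence
$$\zeta(0)=J\xi+e,\qquad\|e\|\lesssim\sqrt T,$$
with $e$ independent of $\xi$.

Suppose that on some interval $[0,s_1]$

$$\|\zeta(s)\|\le\vartheta^s.\tag{4.3}$$

Where $\chi=1$, the two continuity equations give $|\partial_t\log(\rho/\rho_*)|\lesssim\|\zeta\|/\tau$. Since $dt/\tau=ds$, we obtain there

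$$\rho(t,x)\asymp\rho_0(x)\Big(\frac{\tau+|x|^2}{T+|x|^2}\Big)^\alpha.\tag{4.4}$$

In particular $\rho$ and $\varpi$ are bounded. It follows that $\zeta$ solves (4.1) with a source $N$ satisfying

$$\|N\|_\infty\lesssim\|\zeta\|^2+\tau.\tag{4.5}$$

Indeed, $N$ has three parts. The first is $\mathcal B(\zeta,\nabla\zeta)$. The second is the pressure term $-\tau^{3/2}(\chi\varpi w,0)=O(\tau)$. The third occurs only on the torus and equals
$$\tau^{3/2}\big([\chi,\mathcal A]Z+\chi\mathcal B(Z,\nabla Z)-\mathcal B(\chi Z,\nabla(\chi Z))\big).$$
Each point of its support is congruent to a point of the cube with $|x|\ge1/4$. At such points $\sqrt\tau|Z|+\tau|\nabla Z|\lesssim\|\zeta\|+\sqrt\tau$. This gives (4.5).

### 4.3 Choice of the parameter

Fix a small $\varepsilon>0$ and let $T\le\varepsilon^4$. Suppose the solution exists up to $s=n$ and

$$\|\zeta(j)\|<3\varepsilon\vartheta^j\qquad(j=0,\dots,n).\tag{4.6}$$

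While (4.3) holds, Duhamel's formula and (4.5) give, for $s\in[j,j+1]$,
$$\|\zeta(s)\|\lesssim\|\zeta(j)\|+\sup_{[j,s]}\|\zeta\|^2+\varepsilon^2\vartheta^j.$$
Apply a continuity argument successively on these intervals. For $\varepsilon$ small, it shows that the solution exists up to $s=n+1$ with $\|\zeta(s)\|\lesssim\varepsilon\vartheta^s$. This improves (4.3). Moreover,
$$e_n:=\zeta(n+1)-K\zeta(n)\quad\text{satisfies}\quad\|e_n\|\lesssim\varepsilon^2\vartheta^n.$$

Let $\beta:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
$$f_n(\xi)=e_n\prod_{j=0}^n\beta\Big(\frac{\|\zeta(j)\|}{\varepsilon\vartheta^j}\Big)$$
if (4.6) holds, and $f_n(\xi)=0$ otherwise. By continuous dependence and induction on $n$, condition (4.6) defines a relatively open set of parameters, and its subset where $\|\zeta(j)\|\le2\varepsilon\vartheta^j$ for all $j\le n$ is compact. So $f_n$ is continuous. By (4.2), the map
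$$\xi\longmapsto-\Pi e-\sum_{j\ge0}K^{-j-1}\Pi f_j(\xi)$$
is continuous on the closed unit ball of $E$ and has size $O(\varepsilon^2)$. Brouwer's theorem gives a fixed point.

For this $\xi$, define $\tilde\zeta_0=\zeta(0)$ and $\tilde\zeta_{n+1}=K\tilde\zeta_n+f_n$. Since $\Pi\zeta(0)=\xi+\Pi e$,
$$\tilde\zeta_n=K^n(1-\Pi)\zeta(0)+\sum_{j<n}K^{n-1-j}(1-\Pi)f_j-\sum_{j\ge n}K^{n-1-j}\Pi f_j.$$
By (4.2), $\|\tilde\zeta_n\|\le C\varepsilon^2\vartheta^n\le\varepsilon\vartheta^n$. Induction now shows that every factor $\beta$ equals $1$ and that $\zeta(n)=\tilde\zeta_n$ for all $n$.

The solution therefore exists on $[0,T)$, and (4.3) holds for all $s$. This gives the limit of the velocity, and (4.4) gives the assertions on the density. ∎

## 5. Proof of Theorem 2

Solutions that depend only on $x_1$, with $u$ parallel to the first axis, solve the one-dimensional system. So we take $d=1$ and $0<\nu<1$.

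We construct a singular solution up to an error that vanishes to infinite order at the singular point, and absorb the error in $\Phi$. Blow-up with a regular force has been developed for incompressible flows, notably by Córdoba and Martínez-Zoroa. The mechanism here is different.

Let $a_0=a$ if $\gamma=1$, and $a_0=0$ otherwise. Put
$$\mathcal E(V)=V_t+\Lambda(V)V_x-\bar cV_{xx}+a_0\mathsf w(V).$$
For $V=u+cw$ we have $\mathsf w(\Lambda(V)V_x)=(uw)_x$ and $\mathsf w(\bar cV_{xx})=-u_{xx}$.

### Step 1. The inner profile

Consider

$$\bar cB''=\Lambda(B)B',\qquad B(0)=0,\qquad B'(0)=\sigma+2c,\qquad z\ge0.\tag{5.1}$$

For $\sigma=0$ the solution is $2c\tanh z$. In general $(\log|B'|)'=\nu\,\mathsf u(B)-\mathsf w(B)$, which is at most $-1$ when $B$ is near $2c$.

Fix $z_0$ large and then $\sigma>0$ small. Then $|B(z_0)-2c|+|B'(z_0)|$ is small. So $B$ stays near $2c$ for $z\ge z_0$ and converges exponentially, with all its derivatives, to a limit $B_\infty$. The $\mathsf w$-component of (5.1) integrates to $\mathsf u(B)'+\mathsf u(B)\mathsf w(B)=\sigma$. Hence
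$$\mathsf w(B_\infty)>0,\qquad\mathsf u(B_\infty)\,\mathsf w(B_\infty)=\sigma>0.$$

### Step 2. The outer profile

Let $\tau=T-t$ and $y=x/\tau^\mu$. The function $O_0=\tau^{\mu-1}F(y)$ solves $V_t+\Lambda(V)V_x=0$ if

$$(1-\mu)F+(\mu y+\Lambda(F))F'=0.\tag{5.2}$$

We impose $F(0)=B_\infty$.

First take $\mu=1/2$, and write $A=y/2+\mathsf u(F)$ and $W=\mathsf w(F)$. The $\mathsf w$-component of (5.2) gives $AW=\sigma$. Thus $A,W>0$ and $|A-\bar cW|^2\ge2(1-\nu)\sigma$, so $F$ exists on $[0,\infty)$. Moreover
$$(\log F)'=-\frac{A-cW}{2|A-\bar cW|^2},\qquad\text{so}\qquad(\log|F|)'\le\frac\nu\delta(\arg F)'.$$
Since $0<\arg F<\pi$, the function $F$ is bounded.

Choose $M>\sup|F|$, and then $Y$ such that $|\Lambda(V)|\le Y/8$ whenever $|V|\le M$. Now set
$$\epsilon=1/N,\qquad\mu=(1-\epsilon)/2,$$
with $N$ a large integer. By continuous dependence, the solution of (5.2) exists on $[0,Y]$ with $|F|<M$ and $\mathsf w(F)>0$. Beyond $Y$ we have $\operatorname{Re}(\mu y+\Lambda(F))\ge y/8$, so $|F|$ decreases and $F$ is global. The real axis is invariant under (5.2), so $\mathsf w(F)$ stays positive.

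Put $\xi=\tau x^{-1/\mu}=y^{-1/\mu}$ and $G(\xi)=y^{1/\mu-1}F(y)$. Then $O_0=x^{1-1/\mu}G(\xi)$. We have $\frac d{dy}\log G=O(y^{-2})$, so $G$ has a limit at $\xi=0$. It solves
$$(\mu+\xi\Lambda(G))G'=(\mu-1)\Lambda(G)G,$$
which is a regular equation at $\xi=0$. Thus $G$ is smooth up to $0$. Again the real axis is invariant, so $\mathsf w(G(0))>0$.

Consequently $O_0$ is smooth, with $\mathsf w(O_0)>0$, on the punctured quadrant
$$\mathcal Q=\{\tau\ge0,\ x\ge0\}\setminus\{(0,0)\}.$$

### Step 3. Correction to all orders

Let $\omega=\tau+x^{1/\mu}$ and $z=x/\tau^{1-\mu}$, so that $y=\tau^\epsilon z$. We work near the origin. Write $f\in\mathcal O(m)$ if $f$ is smooth on $\mathcal Q$ and $|\partial^\beta f|\lesssim_\beta\omega^{m-|\beta|}$ for every multi-index $\beta$ in $(\tau,x)$. Call $f$ *flat* if it lies in every $\mathcal O(m)$. Flat functions extend smoothly to the origin.

We use two kinds of terms.

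* An *outer term of degree $m$* is a smooth function on $\mathcal Q$ of the form $\tau^m\tilde F(y)$.
* A *layer term of degree $m$* has the form $\tau^m\tilde L(z)$, with $\tilde L$ Schwartz on $[0,\infty)$.

The derivative $\partial_t$ lowers the degree by $1$. The derivative $\partial_x$ lowers it by $\mu$ for outer terms and by $1-\mu$ for layer terms. Both kinds lie in $\mathcal O(m)$. For outer terms this follows from homogeneity, and for layer terms from $1\le\omega/\tau\le1+z^{1/\mu}$.

The derivatives of an outer profile grow at most polynomially. Taylor's formula therefore gives, for every $J$,

$$\tau^m\tilde F(y)\cdot\tau^{m'}\tilde L(z)-\sum_{j<J}\frac{\tilde F^{(j)}(0)}{j!}\,\tau^{m+m'+j\epsilon}z^j\tilde L(z)\in\mathcal O(m+m'+J\epsilon).\tag{5.3}$$

Put $m_n=\mu-1+n\epsilon$. We seek $V\sim\sum_{n\ge0}(O_n+L_n)$, with
$$O_n=\tau^{m_n}F_n(y),\qquad L_n=\tau^{m_n}\big(B_n(z)-B_n(\infty)\big),\qquad F_n(0)=B_n(\infty),\quad B_n(0)=0,$$
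starting from $F_0=F$ and $B_0=B$.

By (5.3) and $N\epsilon=1$, the residual $\mathcal E(V)$ expands in outer terms of degree $m_n-1$ and layer terms of degree $m_n-1-\epsilon$. Call these the terms of order $n$. Those of order $0$ vanish by (5.1) and (5.2). For $n\ge1$, those of order $n$ vanish when

$$\bar cB_n''-\Lambda(B)B_n'-\Lambda(B_n)B'=g_n,\tag{5.4}$$

$$\partial_tO_n+\Lambda(O_0)\partial_xO_n+\Lambda(O_n)\partial_xO_0=h_n.\tag{5.5}$$

Here $g_n$ is Schwartz, $h_n$ is an outer term of degree $m_n-1$, and both are determined by the terms of index less than $n$.

Solve (5.4) with $B_n(0)=B_n'(0)=0$. Since $\operatorname{Re}(c\Lambda(B))\le-1$ for large $z$,
$$|B_n'(z)|\lesssim\int_0^ze^{-(z-z')}\big(e^{-z'}|B_n(z')|+|g_n(z')|\big)\,dz'.$$
Integrating and applying Gronwall's lemma shows that $B_n$ is bounded. The same inequality then shows that $B_n'$ decays rapidly. By (5.4), $B_n-B_n(\infty)$ is Schwartz.

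In the variable $y$, equation (5.5) is a real-linear first-order ODE for $F_n$, with nonvanishing leading coefficient $\mu y+\Lambda(F)$. Solve it with $F_n(0)=B_n(\infty)$. Written for $O_n=x^{m_n/\mu}G_n(\xi)$, the same equation has smooth coefficients up to $\xi=0$, with leading coefficient $-(1+\xi\Lambda(G)/\mu)$. So $O_n$ is smooth on $\mathcal Q$. This completes the induction.

We sum the series by Borel's method. Multiply the $n$-th term, $n\ge1$, by $\psi(\tau/\lambda_n)\psi(x/\lambda_n^\mu)$, where $\psi$ is a cutoff equal to $1$ near $0$. These factors are uniformly bounded in $\mathcal O(0)$ and supported where $\omega\lesssim\lambda_n$. Choose $\lambda_n\to0$ so fast that the derivatives of order $|\beta|\le n$ of the $n$-th product are at most $2^{-n}\omega^{m_n-1-|\beta|}$. The sum $V$ satisfies

$$V-\sum_{n<J}(O_n+L_n)\in\mathcal O(m_J)\ \text{ for all }J,\qquad\mathcal E(V)\text{ is flat},\qquad V|_{x=0}=0.\tag{5.6}$$

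Every trace $\partial_x^{2j}V|_{x=0}$ is flat in $\tau$. To see this by induction, apply $\partial_x^{2j}$ to $\mathcal E(V)$ and solve for $\partial_x^{2j+2}V$. Each quadratic term contains an even-order derivative of order at most $2j$, whose trace is flat, times a factor of polynomial growth.

By Borel's lemma there is a smooth function with these even-order traces and with zero odd-order traces. Its Taylor series at the origin vanishes, so it is flat. After subtracting it, (5.6) still holds and $V$ has a smooth odd extension in $x$.

### Step 4. The density

Write $V=u+cw$. Define an even function $r$ by $r_x=w$ and $r_t(t,0)=-u_x(t,0)$. Then
$$e:=r_t+uw+u_x=\int_0^x\mathsf w(\mathcal E(V))\,dx'$$
is flat. In particular $r$ is smooth on $\mathcal Q$, and its derivatives grow at most polynomially in $1/\omega$. We claim that near the origin

$$r(t,x')\le r(t,x)+C\quad(0\le x'\le x),\qquad -r\asymp\omega^{-\epsilon}.\tag{5.7}$$

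Write $O_0=u^0+cw^0$. Then $w^0\asymp\omega^{\mu-1}$, and since $m_1=-\mu$,
$$w=w^0+\mathsf w(L_0)+O(\omega^{-\mu}),\qquad\int_0^\infty|L_0|\,dx\le C.$$
As $\mu<1/2$, we get $w\ge-C|L_0|$ near the origin. This proves the first claim.

For the second, set
$$r^0=-\epsilon^{-1}(\mu x+\tau u^0)w^0=\tau^{-\epsilon}S(y).$$
The $\mathsf w$-component of (5.2) gives $S'=\mathsf w(F)$. Hence $r^0_x=w^0$ and $r^0_t=-u^0w^0$. The function $S$ increases and tends to $0$ at infinity, so $r^0<0$ for $\tau>0$. At $\tau=0$ we have $r^0=-\mu xw^0/\epsilon<0$. By homogeneity, $-r^0\asymp\omega^{-\epsilon}$.

It remains to check that $r-r^0=O(|\log\omega|)$.

* At $x=0$ this follows from $u_x(t,0)=\sigma\tau^{-1-\epsilon}+O(\tau^{-1})$ and $S(0)=-\sigma/\epsilon$.
* For $x\le\tau^\mu$ it follows from $\int_0^x|w-w^0|\le C$.
* For $x\ge\tau^\mu$ we have $z\ge\tau^{-\epsilon}$, so the layer terms are smaller than every power of $\tau$. Then (5.6) gives $\partial_t(r-r^0)=O(\omega^{-1})$, which we integrate from $\tau=x^{1/\mu}$.

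This proves (5.7).

Let $\rho=\exp r$. By (5.7), every positive power of $\rho$ is flat. In particular $(P'(\rho)-a_0)w$ is flat. Define
$$k=\rho^{-1}\int_0^x\rho\,e\,dx'.$$
Each derivative of $\rho e$ is $O(\rho\,\omega^J)$ for all $J$. By the first part of (5.7), so is each derivative of the integral. The derivatives of $\rho^{-1}$ are bounded by $\rho^{-1}$ times powers of $1/\omega$. Hence $k$ is flat.

The pair $(\rho,u-k)$ satisfies the continuity equation exactly. It satisfies the first equation of (2.1), with $\Phi=0$, up to a flat error.

### Step 5. Extension to the torus

Take a cutoff $0\le\chi(t,x)\le1$, even in $x$, equal to $1$ near $(T,0)$ and with small support. Put
$$\tilde\rho=\chi\rho+(1-\chi)m(t),\qquad m(t)=\frac{1-\int\chi\rho\,dx}{\int(1-\chi)\,dx},\qquad\tilde u=-\frac1{\tilde\rho}\int_0^x\tilde\rho_t\,dx'.$$
The density $\tilde\rho$ is even, has mass $1$, and is smooth and positive on $([0,T]\times\mathbb T)\setminus\{(T,0)\}$. So $\tilde u$ is odd, periodic and smooth on the same set. The pair equals $(1,0)$ near $t=0$ and equals $(\rho,u-k)$ near $(T,0)$.

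Let $f$ be its residual in the first equation of (2.1) with $\Phi=0$, taken as left side minus right side. Then $f$ is odd, smooth away from $(T,0)$ and flat at $(T,0)$. Hence $\Phi=-\int_0^xf$ is smooth on $[0,T]\times\mathbb T$ and vanishes near $t=0$. Extend it smoothly to $t>T$ with compact support.

With this potential, $(\tilde\rho,\tilde u)$ solves (QNS) on $[0,T)$. By (5.7), $\tilde\rho(t,0)\to0$. For fixed large $z$,
$$\tau^{1-\mu}\,\tilde u(t,\tau^{1-\mu}z)\longrightarrow\mathsf u(B(z))>0,$$
so the velocity blows up. ∎

## 6. Proof of Theorem 3

Suppose the maximal time $T$ is finite. We first note that $P'(\rho)$ is bounded on $[0,T)$. This is trivial if $\gamma=1$. If $d=1$, choose $H\ge0$ with $H''=P'/\rho$. The energy
$$\mathsf E=\int\tfrac12\rho u^2+2|\partial_x\sqrt\rho|^2+H(\rho)$$
satisfies $\mathsf E'\le-\int\rho u\Phi_x\le C(1+\mathsf E)$. So $\sqrt\rho$ is bounded in $H^1\subset L^\infty$.

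Next we show that $Z\in L^p((0,T)\times\mathbb T^d)$ for all $p<\infty$.

**The case $d=1$, $\nu>1$.** Here $c$ and $c'$ are distinct and positive. We use both effective velocities, as in [4]. The field $w$ is a multiple of their difference. The maximum principle for (2.2) and Gronwall's lemma bound both of them, and hence $Z$.

**The case $\nu=1$.** Let $v=u+w$, $r=\log\rho$ and $\mathcal M=\partial_t+(u-w)\cdot\nabla-\Delta$. Then
$$\mathcal Mv=-P'w-\nabla\Phi,\qquad\mathcal Mr=-\operatorname{div}v-|w|^2.$$
For $t_0<t_1<T$, let $M=1+2\sup_{[t_0,t_1]\times\mathbb T^d}|v|^2$. Following [10, 14], we compute
$$\mathcal M\big(\tfrac12|v|^2+r\big)=-|\nabla v|^2-\operatorname{div}v-|w|^2-v\cdot(P'w+\nabla\Phi)\le CM.$$
At a spatial maximum of $|v|^2/(2M)-r$ we have $w=(\nabla v)^{\mathsf T}v/M$, so $|w|^2\le|\nabla v|^2/(2M)$. At such a point,
$$\mathcal M\Big(\frac{|v|^2}{2M}-r\Big)\le-\frac{|\nabla v|^2}{2M}+C|\nabla v|+C\le CM.$$
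By the maximum principle, both $\frac12|v|^2+r$ and $-r$ are at most $C(t_0)+CM(T-t_0)$ on $[t_0,t_1]$. Adding these bounds gives $M\le C(t_0)+CM(T-t_0)$.

For $t_0$ close to $T$, this bounds $v$, and then $r$, independently of $t_1$. Finally $\rho_t-\Delta\rho=-\operatorname{div}(\rho v)$, so maximal $L^p$ regularity for the heat equation gives $\nabla\rho\in L^p$. Thus $Z\in L^p$.

**Conclusion.** Fix $p>d+2$. Duhamel's formula for (2.3) gives
$$\|Z(t)\|\le C(t_0)+C\sup_{[t_0,t]}\|Z\|\int_{t_0}^t(t-t')^{-\frac12-\frac d{2p}}\big(1+\|Z(t')\|_{L^p}\big)\,dt'.$$
By Hölder's inequality, the integral tends to $0$ as $t_0\to T$, uniformly in $t$. So $\|Z\|$ stays bounded and the solution continues past $T$, a contradiction. ∎

The first part of the Corollary follows from Theorems 2 and 3. The second follows from Theorems 1 and 3, since any $\kappa>\nu$ satisfies (1.1) for large $d$.
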